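\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\theoremstyle{remark}
\newtheorem{remark}[thm]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Dirac operators in the Maxwell field on $\R^3$\\
and the condensate of quenched QED$_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the massless Dirac operator on $\R^3$ whose magnetic field is
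distributed according to the Gibbs measure of the field energy, with no
ultraviolet cutoff. We prove that its density of states is locally bounded
above and below by positive constants, also at zero energy. It follows that
quenched three-dimensional quantum electrodynamics has a fermion condensate
which neither vanishes nor diverges in the massless limit. We also prove that
the correlation length in the Goldstone channel diverges in this limit.
\end{abstract}

\medskip\noindent
{\it Running title:} Dirac operators in the Maxwell field

\section{Introduction}

Loss and Yau discovered in \cite{LY} that the Dirac operator
\begin{equation}\label{eq:dirac}
 \D_A=\sigma\cdot(-i\nabla-A)
\end{equation}
on $L^2(\R^3;\C^2)$ can have a zero mode although the field $B=\curl A$ has
finite energy. Such fields make atoms of large charge collapse \cite{FLL}.
Erd\H os and Solovej \cite{ES} explained the example geometrically and
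produced kernels of every dimension. It is now known that fields with a zero
mode are exceptional \cite{BE,El}, and that the field of Loss and Yau has the
least $L^{3/2}$ norm among them \cite{FL,WZ}.

These results concern individual fields. They leave open how much weight the
zero modes carry when one integrates over all fields, a question which
motivated much of the work on them in quantum electrodynamics \cite{Fry,AMN}.
The natural measure is given by the field energy itself,
\begin{equation}\label{eq:gibbs}
 \mbox{const}\cdot\exp\Big(-\frac1{2e^2}\int|B|^2\Big)\,dA .
\end{equation}
It describes a classical magnetic field in thermal equilibrium. It is also the
Euclidean measure of quenched three-dimensional quantum electrodynamics
(QED$_3$) with charge $e$. The word quenched means that the fermions do not act
back on the field.

In this paper we determine the order of the density of states $\rho_e$ of
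(\ref{eq:dirac}) under the measure (\ref{eq:gibbs}). Without a field the
density is $\lambda^2/2\pi^2$. With the field we prove that
\begin{equation}\label{eq:intro}
 c\,e^4\le\rho_e(\lambda)\le C\,e^4
 \qquad\mbox{for almost all }|\lambda|\le e^2 ,
\end{equation}
with absolute constants $0<c\le C<\infty$. The volume is infinite and there
is no ultraviolet cutoff.

By the relation of Banks and Casher \cite{BC}, the lower bound says that the
flavor symmetry (often called chiral symmetry) of quenched QED$_3$ is
spontaneously broken. Symmetry breaking in QED$_3$ has been studied since
\cite{Pi,ABKW}. For the quenched theory the evidence comes from approximate
gap equations and from simulations \cite{HK}. Karthik and Narayanan \cite{KN}
extrapolated their data to the continuum and obtained the condensate
$1.5(1)\cdot10^{-4}e^4$. They stressed that it appears to be finite, in
contrast to quenched condensates in even dimensions. The two inequalities in
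(\ref{eq:intro}) prove that it is nonzero and finite. To our knowledge neither
was known. The eigenvalue inequalities of Vafa and Witten \cite{VW} hold for
every field, but they give only of order $E^3$ states per unit volume in
$[-E,E]$, as in the free case, while (\ref{eq:intro}) gives of order $E$.

Upper and lower bounds on the density of states for random {\it scalar}
potentials go back to Wegner \cite{We}; see also \cite{CHK,HM}. They use that
raising the potential raises every eigenvalue. A vector potential has no such
monotonicity. Erd\H os and Hasler \cite{EH} obtained a Wegner estimate for
certain positive random fields in the plane by using Fourier modes on
arbitrarily short scales, and short scales will be essential here too. For
Weyl semimetals with short range disorder, whether the density vanishes at
zero has been much debated in physics \cite{NHS,BDA,Wi}; random vector
potentials are studied in \cite{SDB}.

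Our main observation is that helicity restores monotonicity. Take the modes of
$A$ of one high frequency, amplify those of positive helicity, and damp those
of negative helicity. On spinors of bounded energy this change acts, up to a
small error, as a scalar potential of definite sign. It can be carried out
locally, and then it changes the measure (\ref{eq:gibbs}) by a controlled
factor, uniformly in the volume. We obtain a segment through a typical field
along which all eigenvalues near zero move in the same direction. An index
argument then shows that some field on the segment has a zero mode.

Sect.~\ref{sec:field} defines the field. It is a distribution, so the operator
(\ref{eq:dirac}) has to be constructed, which is done in
Sect.~\ref{sec:operator}. The construction uses ideas from paracontrolled
calculus \cite{GIP}, applied to planar white noise magnetic fields in
\cite{MM}, and a factorization of the kind used for the Nelson model in
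\cite{LS}. Sect.~\ref{sec:helicity} contains the helicity estimate, and
Sect.~\ref{sec:segment} produces the zero modes. The main results are
Theorems~\ref{thm:main} and \ref{thm:condensate} in Sect.~\ref{sec:main}.
In a quenched theory a condensate could in principle come from localized
states and have no long range correlations \cite{GS}. In
Sect.~\ref{sec:goldstone} we show that the correlation length does diverge
(Theorem~\ref{thm:goldstone}). Two standard tools are proved in the Appendix.

\section{The Maxwell field}\label{sec:field}

We set $e=1$ and restore $e$ by scaling in Sect.~\ref{sec:main}. Let
$\T_L=(\R/L\Z)^3$ and $\T_\infty=\R^3$. Throughout, $L$ is $\infty$ or an
integer larger than a suitable absolute constant. Constants $c,C$ may change
from line to line.

\begin{defi}[Maxwell field]
The Maxwell field on $\T_L$ is the real centered Gaussian distribution $A$
with covariance
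$$
 \E\,A^i(x)A^j(y)=\frac1{L^3}\sum_{0\ne k\in(2\pi/L)\Z^3}
 \frac1{|k|^2}\Big(\delta_{ij}-\frac{k_ik_j}{|k|^2}\Big)e^{ik\cdot(x-y)} .
$$
For $L=\infty$ we replace $L^{-3}\sum_k$ by $(2\pi)^{-3}\int dk$.
\end{defi}

This is (\ref{eq:gibbs}) in the Coulomb gauge. For $L<\infty$ it is the
standard Gaussian measure associated with the Hilbert space $H$ of divergence
free fields of mean zero, with $(h,h')_H=\int h\cdot\curl\curl h'$.

The letters $N,N',M,n,\Lambda$ denote numbers in $\{1,2,4,\dots\}$. Fix a
smooth, radial, nonincreasing function $\varphi$, equal to $1$ for $|k|\le1$
and to $0$ for $|k|\ge2$. Put
$$
 A_{\le\Lambda}=\varphi(-i\nabla/\Lambda)A,\qquad A_1=A_{\le1},\qquad
 A_N=A_{\le N}-A_{\le N/2}\quad(N\ge2).
$$
For $N\ge2$ let $a_N=\curl(-\Delta)^{-1}A_N$. Then $a_N$ is divergence free
and $\curl a_N=A_N$. The symmetry $k\to-k$, and the symmetry of the covariance
in $i,j$, give
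\begin{equation}\label{eq:means}
 \E\,a_N(x)\otimes A_{N'}(x)=0,\qquad \E\,A_N(x)\times A_{N'}(x)=0 .
\end{equation}
The numbers $\E\,A_N(x)\cdot A_{N'}(x)$ are nonnegative and vanish unless
$N'\in\{N/2,N,2N\}$. Their sum satisfies
\begin{equation}\label{eq:mu}
 cN\le\mu_N:=\sum_{N'}\E\,A_N(x)\cdot A_{N'}(x)\le CN\qquad(N\ge2).
\end{equation}

\begin{defi}[Window]
A window is an open cube of finite side $b\le L$, together with two smooth
functions $\zeta,\chi$ with values in $[0,1]$, compactly supported in the
cube, such that $\zeta\chi=\chi$. We identify the cube with a fundamental
domain of $\T_b$. If $L<\infty$ we also allow the {\it full window} $b=L$,
$\zeta=\chi=1$.
\end{defi}

\begin{lm}[Gaussian estimates]\label{lm:gauss}
For each window there is a random variable $K\ge1$ with the following
properties. On the cube,
\begin{equation}\label{eq:sup}
 |\nabla^rA_N|\le KN^{r+0.51},\qquad |\nabla^ra_N|\le KN^{r-0.49}
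 \qquad(0\le r\le4).
\end{equation}
If $N,N'\ge2$, $u\in\{a_N,N^{-1}A_N\}$ and $\eta\in\{\zeta^2,\chi\}$, then
\begin{equation}\label{eq:quad}
 \big\|\eta\,(u\otimes A_{N'}-\E\,u\otimes A_{N'})\big\|_{H^{-2}(\T_b)}
 \le K\max(N,N')^{-1/2}.
\end{equation}
Every moment of $K$ is bounded by a constant depending only on its order and
on the window up to translation.
\end{lm}

The proof is in the Appendix. In particular, for a fixed window the moments
of $K$ are bounded uniformly in $L$.

\section{The Dirac operator in the Maxwell field}\label{sec:operator}

We first work on the torus $\T_b$ of a window; constants may depend on the
window. Write $\D_0=-i\sigma\cdot\nabla$. The norm of $H^a$ is $\|\cdot\|_a$,
the norm of an operator from $H^a$ to $H^{a'}$ is $\|\cdot\|_{a\to a'}$, and
indices $0$ are omitted. The Schatten classes are denoted by $S_q$. We fix
$$
 \alpha=0.47,\qquad\gamma=0.005,
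$$
and let $P_N$ be the projection onto the Fourier modes with $|p|\le N^{1/10}$.

\begin{defi}[Oscillating pair]
Two smooth Hermitian $2\times2$ matrix functions $(V,Y)$ on $\T_b$ form an
oscillating pair of frequency $N$ and size $K$ if
$$
 \|V\|_{L^\infty}+\|\nabla Y\|_{L^\infty}\le KN^{0.51},\qquad
 \|Y\|_{L^\infty}+\Big\|V+i\sum_j\sigma_j\partial_jY\Big\|_{L^\infty}
 \le KN^{-0.49}.
$$
We associate with the pair the operator $U=YP_N$.
\end{defi}

Our examples come from the identity
\begin{equation}\label{eq:curl}
 -i\sum_j\sigma_j\partial_j(\sigma\cdot v)
 =\sigma\cdot\curl v-i\,\mbox{div}\,v .
\end{equation}

\begin{lm}[Estimates for oscillating pairs]\label{lm:pair}
Let $(V,Y)$ and $(V',Y')$ be oscillating pairs of frequencies $N,N'$ and size
$K$, and let $Z$ be a smooth matrix function. Then
\begin{align}
 \|U\|_{0\to\alpha}&\le CKN^{-0.02},\label{eq:p1}\\
 \|V-\D_0U-U^*\D_0\|_{\alpha\to-\alpha}&\le CKN^{-\gamma},\label{eq:p2}\\
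 \|U^*\D_0U'-P_NYV'P_{N'}\|&\le CK^2(NN')^{-0.39},\label{eq:p3}\\
 \|P_NZP_{N'}\|&\le C\max(N,N')^{0.35}\|Z\|_{H^{-2}}.\label{eq:p4}
\end{align}
\end{lm}

\begin{proof}
We have $\|U\|\le KN^{-0.49}$ and $\|U\|_{0\to1}\le CKN^{0.51}$, and
(\ref{eq:p1}) follows by interpolation. The Leibniz rule gives
\begin{equation}\label{eq:leib}
 \|\D_0U-VP_N\|\le CKN^{-0.39},
\end{equation}
which, applied to the second pair, yields (\ref{eq:p3}).

Besides $|\langle f,Vg\rangle|\le KN^{0.51}\|f\|\|g\|$ we have, by an
integration by parts,
$$
 |\langle f,Vg\rangle|\le CKN^{-0.49}\big(\|f\|_1\|g\|+\|f\|\|g\|_1\big).
$$
The second bound shows that $\|P_NVP_N\|\le CKN^{-0.39}$. Now split $f$ and $g$
at frequency $N$. Use the second bound when both factors have low frequency
and the first bound otherwise. This gives
$$
 |\langle f,Vg\rangle|\le CKN^{0.51-\alpha}
 \big(\|f\|_\alpha\|g\|+\|f\|\|g\|_\alpha\big).
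$$
With $P_N^\perp=1-P_N$ we have $\|P_N^\perp f\|\le N^{-\alpha/10}\|f\|_\alpha$,
so $\|P_N^\perp VP_N^\perp\|_{\alpha\to-\alpha}\le CKN^{-0.007}$. Since
$V-VP_N-P_NV=P_N^\perp VP_N^\perp-P_NVP_N$, we obtain (\ref{eq:p2}) from
(\ref{eq:leib}).

Finally, if $f,g$ have frequencies at most $t\ge1$, then
$\|\bar f\otimes g\|_2\le Ct^2\|f\|_{L^\infty}\|g\|\le Ct^{7/2}\|f\|\|g\|$.
This proves (\ref{eq:p4}).
\end{proof}

\begin{prop}[The operator in a window]\label{prop:window}
Let $\hat\D^\Lambda=\D_0-\zeta\,\sigma\cdot A_{\le\Lambda}$ on $\T_b$ and
$\hat G^\Lambda=(\hat\D^\Lambda-i)^{-1}$. There is a self-adjoint operator
$\hat\D$ such that
$$
 \|\hat G^\Lambda-(\hat\D-i)^{-1}\|\le CK^C\Lambda^{-\gamma},\qquad
 \|\hat G^\Lambda\|_{S_{7/2}}\le CK^C .
$$
In particular the resolvents converge in $S_4$.
\end{prop}

\begin{proof}
By (\ref{eq:sup}) and (\ref{eq:curl}), $V_N=\zeta\sigma\cdot A_N$ and
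$Y_N=\zeta\sigma\cdot a_N$ form an oscillating pair of size $CK$ for $N\ge2$.
Let $U_N=Y_NP_N$. By (\ref{eq:p1}) we can choose $M\le CK^{50}$ with
$\sum_{N>M}\|U_N\|_{0\to\alpha}\le1/2$. Put
$$
 U=\sum_{M<N\le\Lambda}U_N,\qquad\Gamma=1-U .
$$
Then $\Gamma$ has an inverse of norm at most $2$ on both $L^2$ and $H^\alpha$,
and
\begin{equation}\label{eq:factor}
 \hat\D^\Lambda=\Gamma^*\D_0\Gamma-W,
\end{equation}
where
$$
 W=\sum_{N\le\min(M,\Lambda)}V_N
 +\sum_{M<N\le\Lambda}(V_N-\D_0U_N-U_N^*\D_0)+U^*\D_0U .
$$
By (\ref{eq:means}), (\ref{eq:quad}), (\ref{eq:p3}) and (\ref{eq:p4}),
$\|U_N^*\D_0U_{N'}\|\le CK^2\max(N,N')^{-0.15}$, which is summable. Let a
prime refer to a second cutoff $\Lambda'\ge\Lambda$. Using also (\ref{eq:p1})
and (\ref{eq:p2}) we find
\begin{equation}\label{eq:W}
 \|W\|_{\alpha\to-\alpha}\le CK^C,\qquad
 \|W-W'\|_{\alpha\to-\alpha}+\|\Gamma-\Gamma'\|_{0\to\alpha}
 \le CK^C\Lambda^{-\gamma}.
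\end{equation}

For $\psi\in H^1$, (\ref{eq:factor}) gives
$\|\Gamma\psi\|_{1-\alpha}\le C\|\hat\D^\Lambda\psi\|_{-\alpha}
+CK^C\|\psi\|_\alpha$. Now $\|\psi\|_\alpha\le2\|\Gamma\psi\|_\alpha$ and
$\alpha<1-\alpha$. Interpolating between $L^2$ and $H^{1-\alpha}$ we obtain
\begin{equation}\label{eq:apriori}
 \|\psi\|_\alpha+\|\Gamma\psi\|_{1-\alpha}
 \le CK^C\big(\|\hat\D^\Lambda\psi\|_{-\alpha}+\|\psi\|\big).
\end{equation}
Thus $\hat G^\Lambda$ and its adjoint are bounded by $CK^C$ from $L^2$ to
$H^\alpha$, hence also from $H^{-\alpha}$ to $L^2$. A second use of
(\ref{eq:apriori}) bounds them from $H^{-\alpha}$ to $H^\alpha$. Since
$7\alpha>3$, the operator $(1-\Delta)^{-\alpha/2}$ is in $S_7$, and the
$S_{7/2}$ bound follows.

For $\psi=\hat G^\Lambda f$ and $\psi'=(\hat G^{\Lambda'})^*g$,
(\ref{eq:factor}) gives
\begin{align*}
 \langle g,(\hat G^\Lambda-\hat G^{\Lambda'})f\rangle
 ={}&\langle\D_0\Gamma'\psi',(\Gamma'-\Gamma)\psi\rangle
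 +\langle(\Gamma'-\Gamma)\psi',\D_0\Gamma\psi\rangle\\
 &+\langle\psi',(W-W')\psi\rangle .
\end{align*}
By (\ref{eq:W}) and (\ref{eq:apriori}), $\hat G^\Lambda$ converges in norm at
the stated rate. Call the limit $\hat G$.

By the Trotter--Kato theorem \cite[Theorem VIII.22]{RS}, $\hat G$ is the
resolvent of a self-adjoint operator if its range is dense. Suppose that
$\hat G^*g=0$ and let $\psi_\Lambda=(\hat G^\Lambda)^*g$. Then
$\psi_\Lambda\to0$ in $L^2$. Since $\Gamma\psi_\Lambda$ is bounded in
$H^{1-\alpha}$, also $\psi_\Lambda\to0$ in $H^\alpha$. For smooth $u$ the
spinor $\Gamma^{-1}u$ is smooth, and
$$
 \langle g,\Gamma^{-1}u\rangle
 =\langle\psi_\Lambda,\Gamma^*\D_0u-(W+i)\Gamma^{-1}u\rangle\to0 ,
$$
because the second entry on the right is bounded in $H^{-\alpha}$. The
operators $\Gamma^{-1}$ converge to an invertible operator on $L^2$, so $g=0$.
\end{proof}

No counterterm is needed. The reason is the first identity in
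(\ref{eq:means}).

\begin{defi}[Admissible potentials]
Let $L<\infty$. A real distribution $A$ on $\T_L$ is admissible if
$\D^\Lambda=\D_0-\sigma\cdot A_{\le\Lambda}$ converges in the norm resolvent
sense to a self-adjoint operator. We denote the limit by $\D_A$.
\end{defi}

The resolvent of $\D_A$ is compact. If $h$ is smooth and real, then $A+h$ is
admissible and $\D_{A+h}=\D_A-\sigma\cdot h$.

\begin{thm}[Existence of the Dirac operator]\label{thm:exist}
For $L<\infty$ the Maxwell field is almost surely admissible. For $L=\infty$
the operators $\D^\Lambda$ converge almost surely in the strong resolvent
sense to a self-adjoint operator $\D_A$.
\end{thm}

\begin{proof}
The first statement is Prop.~\ref{prop:window} for the full window. On $\R^3$
the operator $\D^\Lambda$ has smooth coefficients. It is essentially
self-adjoint on $C_c^\infty$, and its unitary group propagates with speed at
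most one \cite{Ch}. If $u$ has compact support and $|t|\le t_0$, then
$e^{it\D^\Lambda}u=e^{it\hat\D^\Lambda}u$ for any window in which $\zeta=1$
within distance $t_0+1$ of the support. By Prop.~\ref{prop:window} the groups
therefore converge strongly, locally uniformly in $t$. The limit is a strongly
continuous unitary group, and $\D_A$ is its generator.
\end{proof}

The Dirac operator is compared with the operator in a window as follows. Let
$\theta$ be smooth, with $\zeta=1$ on its support. For nonreal $z$ let $G$ and
$\hat G$ be the resolvents of $\D^\Lambda$ and $\hat\D^\Lambda$ at $z$. Then
\begin{equation}\label{eq:local}
 \theta G=\hat G\,\big(\theta-i(\sigma\cdot\nabla\theta)G\big).
\end{equation}
Hence $\theta G$ is bounded by $CK^C$ in $S_4$, and it converges in $S_4$ as
$\Lambda\to\infty$. The same holds with $\nabla\theta$ in place of $\theta$.
Multiply (\ref{eq:local}) on the right by a second resolvent $G'$ of
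$\D^\Lambda$. We see that
\begin{equation}\label{eq:HS}
 \|\theta GG'\|_{S_2}\le CK^C,\quad\mbox{and $\theta GG'$ converges in $S_2$
 as $\Lambda\to\infty$.}
\end{equation}

\begin{defi}[Density of states]
With $\square=[0,1]^3$, the density of states measure is
$\nu_L(f)=\E\Tr[\one_\square f(\D_A)\one_\square]$. We write $\nu=\nu_\infty$.
\end{defi}

By translation invariance,
$\E\Tr[\sqrt w f(\D_A)\sqrt w]=\nu_L(f)\int w$ for $w,f\ge0$. For $L<\infty$,
$\nu_L(I)$ is thus the expected number of eigenvalues in $I$ per unit volume.
By (\ref{eq:HS}),
\begin{equation}\label{eq:tempered}
 \sup_{L\le\infty}\int(1+\lambda^2)^{-2}\,d\nu_L(\lambda)<\infty .
\end{equation}

\begin{prop}[Thermodynamic limit]\label{prop:thermo}
$\nu_L\to\nu$ vaguely as $L\to\infty$.
\end{prop}

\begin{proof}
By (\ref{eq:tempered}) it suffices to test with Schwartz functions $f$ whose
Fourier transform has compact support. Finite propagation speed gives
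$\nu_L(f)=\E\Tr[\one_\square f(\hat\D)]$ for a fixed large window and all
large $L\le\infty$. Write $f(\lambda)=(\lambda-i)^{-4}g(\lambda)$, where $g$
vanishes at infinity. Prop.~\ref{prop:window} then shows that
$\E\Tr[\one_\square f(\hat\D^\Lambda)]\to\nu_L(f)$ as $\Lambda\to\infty$,
uniformly in $L$.

For fixed $\Lambda$ the trace is a continuous and polynomially bounded
function of $\zeta A_{\le\Lambda}\in C(\T_b;\R^3)$. These Gaussian fields have
bounded moments in $C^1$, and their covariances are convergent Riemann sums.
So they converge in law as $L\to\infty$, and the expectations converge.
\end{proof}

\section{Helicity as a scalar potential}\label{sec:helicity}

In this section and the next $L<\infty$, and no constant depends on $L$.
Choose a smooth partition of unity $\chi_j=\chi_0(\cdot-j)$,
$j\in(\Z/L\Z)^3$, with $\chi_0\ge0$ supported in $[-1,1]^3$. Let
$Q_j=j+(-4,4)^3$. Let $\zeta_j=\zeta_0(\cdot-j)$ be a cutoff function supported
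in $Q_j$ and equal to $1$ on $j+[-3,3]^3$. These data form a window with $b=8$.
In expressions involving $\chi_j$, the projection $P_N$ is that of this
window. For $N\ge2$ define
\begin{equation}\label{eq:X}
 X_{j,N}(A)=\frac1{2\mu_N}\curl(\chi_jA_N)\in H .
\end{equation}
The sum over $j$ is a positive multiple of $\curl A_N$. Adding it to $A$
amplifies one helicity and damps the other.

The normalization is explained by a formal calculation. On small scales a
spinor of bounded energy looks like $(1+\sigma\cdot a)u$, where $\curl a=A$
and $u$ varies slowly. The oscillating part of its spin density
$\psi^*\sigma\psi$ is then $2|u|^2a$. Integrating against (\ref{eq:X}) gives
about $\mu_N^{-1}\int\chi_j|u|^2A\cdot A_N\approx\int\chi_j|u|^2$. We now make
this precise.

\begin{defi}[Defect]\label{defi:defect}
For admissible $A$ let $\varepsilon_{j,N}(A)$ be the least number
$\varepsilon\ge0$ such that
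\begin{equation}\label{eq:defect}
 \Big|\langle\psi,\sigma\cdot X_{j,N}(A)\psi\rangle-\int\chi_j|\psi|^2\Big|
 +\|P_N^\perp\chi_j\psi\|^2
 \le\varepsilon\int_{Q_j}\big(|\psi|^2+|\D_A\psi|^2\big)
\end{equation}
for all $\psi$ in the domain of $\D_A$. Put
$$
 p_{j,N}(A)=\|\zeta_jA\|_{H^{-1}}
 +\sum_{r=0}^4N^{-r}\|\nabla^rA_N\|_{L^\infty(Q_j)} .
$$
The defect of $A$ is
$\delta_{j,N}(A)=\varepsilon_{j,N}(A)+N^{-1}p_{j,N}(A)$.
\end{defi}

\begin{thm}[The defect is small]\label{thm:helicity}
For the Maxwell field and every $1\le q<\infty$,
$$
 \E\,\delta_{j,N}(A)^q\le C_qN^{-\gamma q}.
$$
\end{thm}

\begin{proof}
We show that $\delta_{j,N}\le CK^CN^{-\gamma}$, where $K$ belongs to the
$j$-th window, and we drop $j$. By (\ref{eq:sup}) and $A_{N'}=\curl a_{N'}$ we
have $\|\zeta A\|_{H^{-1}}\le CK$. Hence $N^{-1}p_N\le CKN^{-0.49}$.

Let $\Lambda\ge2N$, let $\psi\in H^1(\T_8)$, and use the notation in the proof
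of Prop.~\ref{prop:window}. We write $\simeq$ for equality up to an error
bounded by
$$
 CK^CN^{-\gamma}\big(\|\psi\|^2+\|\hat\D^\Lambda\psi\|^2\big).
$$
By (\ref{eq:mu}), (\ref{eq:sup}) and (\ref{eq:curl}), the matrices
$\sigma\cdot X_N$ and $Y=(2\mu_N)^{-1}\chi\,\sigma\cdot A_N$ form an
oscillating pair of frequency $N$ and size $CK$. By (\ref{eq:p2}) and
(\ref{eq:apriori}),
$$
 \langle\psi,\sigma\cdot X_N\psi\rangle\simeq
 2\re\langle YP_N\psi,\D_0\Gamma\psi\rangle
 +2\re\langle YP_N\psi,\D_0U\psi\rangle .
$$
The first term is at most
$C\|YP_N\psi\|_\alpha\|\Gamma\psi\|_{1-\alpha}\simeq0$. To the second we apply
(\ref{eq:p3}), and obtain
$$
 \langle\psi,\sigma\cdot X_N\psi\rangle\simeq
 2\re\sum_{M<N'\le\Lambda}\langle P_N\psi,YV_{N'}P_{N'}\psi\rangle .
$$
By (\ref{eq:quad}) and (\ref{eq:p4}) we may replace $YV_{N'}$ by its
expectation, since $\sum_{N'}\max(N,N')^{-0.15}\le CN^{-\gamma}$. By
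(\ref{eq:means}) and (\ref{eq:mu}),
$$
 2\,\E\,YV_{N'}=t_{N'}\chi,\qquad
 t_{N'}=\mu_N^{-1}\,\E\,A_N\cdot A_{N'}\ge0,\qquad t_{N/2}+t_N+t_{2N}=1 ,
$$
and the other $t_{N'}$ vanish. In these three terms the projections can be
removed at the cost of $CN^{-\alpha/10}\|\psi\|_\alpha^2$. If $N>2M$, all
three occur in the sum. If $N\le2M$, the missing ones contribute at most
$\|\psi\|^2\le(2M/N)^\gamma\|\psi\|^2\simeq0$. Therefore
$$
 \langle\psi,\sigma\cdot X_N\psi\rangle\simeq\int\chi|\psi|^2 .
$$
Also $\|P_N^\perp\chi\psi\|^2\le CN^{-\alpha/5}\|\psi\|_\alpha^2\simeq0$.

Now let $\psi\in H^1(\T_L)$. Apply these estimates to $\theta\psi$, where
$\theta=1$ on the support of $\chi$ and $\zeta=1$ on the support of $\theta$.
Since
$\hat\D^\Lambda\theta\psi=\theta\D^\Lambda\psi-i(\sigma\cdot\nabla\theta)\psi$,
we get (\ref{eq:defect}) with $\D^\Lambda$ in place of $\D_A$ and
$\varepsilon=CK^CN^{-\gamma}$. Finally, for $\psi$ in the domain of $\D_A$ put
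$\psi_\Lambda=(\D^\Lambda-i)^{-1}(\D_A-i)\psi$. Then $\psi_\Lambda\to\psi$ and
$\D^\Lambda\psi_\Lambda\to\D_A\psi$, so the inequality passes to the limit.
\end{proof}

\begin{lm}[Stability of the defect]\label{lm:stable}
If $A$ is admissible and $h$ is smooth and real with $\|h\|_{L^\infty}\le1$,
then
$$
 \delta_{j,N}(A+h)\le3\,\delta_{j,N}(A)+C\|h\|_{L^\infty}.
$$
\end{lm}

\begin{proof}
The map $X_{j,N}$ is linear, $p_{j,N}$ is a seminorm, and
$\|X_{j,N}(h)\|_{L^\infty}\le Cp_{j,N}(h)\le C\|h\|_{L^\infty}$. Moreover
$|\psi|^2+|\D_A\psi|^2\le3(|\psi|^2+|\D_{A+h}\psi|^2)$ pointwise.
\end{proof}

\section{Zero modes on a segment of fields}\label{sec:segment}

We now add up the fields $X_{j,N}$ with positive, slowly varying weights, so
that the errors in (\ref{eq:defect}) can be absorbed. The weights decay away
from the origin, which keeps the change of the measure bounded. The
frequencies increase, which makes all the defects small at once.

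Given $\ell\ge1$, $n\ge2$ and $\kappa>0$, let $r_j=1+|j|/\ell$, where $|j|$ is
the distance to $0$ in $\T_L$. Let $N_j$ be the least power of two with
$N_j\ge nr_j$. Put $w_j=\kappa r_j^{-10}$ and
$$
 w=\sum_jw_j\chi_j,\qquad TA=\sum_jw_jX_{j,N_j}(A),\qquad
 \delta(A)=\max_j\delta_{j,N_j}(A).
$$
Neighboring weights are comparable, so with absolute constants
\begin{equation}\label{eq:T}
 \sum_jw_j\one_{Q_j}\le Cw,\qquad
 \|TA\|_{L^\infty}\le C\kappa n\,\delta(A),\qquad
 \|Th\|_{L^\infty}\le C\kappa\|h\|_{L^\infty}.
\end{equation}
We always assume that $\kappa n\le c_0$. Here $c_0$ is so small that $w\le1$,
$\|TA\|_{L^\infty}\le\delta(A)$ and
$\|Th\|_{L^\infty}\le\frac12\|h\|_{L^\infty}$. Theorem~\ref{thm:helicity} and
$\sum_jr_j^{-4}\le C\ell^3$ give
\begin{equation}\label{eq:tail}
 \Pb(\delta(A)>t)\le C_q\,t^{-q}\ell^3n^{-\gamma q}\qquad(\gamma q\ge4).
\end{equation}

\begin{lm}[Change of measure]\label{lm:measure}
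For $-1\le s\le1$ there is a positive function $J_s$ such that
$\E\,F(A)=\E[F(A+sTA)J_s(A)]$ for all measurable $F\ge0$. If $\delta(A)\le1$,
then $|\log J_s(A)|\le C(\beta+\beta^2)$, where $\beta=\kappa n^5\ell^3$.
\end{lm}

\begin{proof}
The field $TA$ depends linearly on finitely many Fourier modes of $A$. These
modes and the range of $T$ span a finite dimensional space of smooth fields in
$H$. On this space $T$ has spectral radius at most $1/2$, and the usual change
of variables gives
$$
 J_s(A)=\det(1+sT)\exp\Big(-s(A,TA)_H-\frac{s^2}2\|TA\|_H^2\Big).
$$
From (\ref{eq:X}) we have $\|X_{j,N}\|_H\le CNp_{j,N}$ and
$$
 |(A,X_{j,N})_H|\le CN^{-1}\|\zeta_jA\|_{H^{-1}}\|\chi_jA_N\|_{H^4}
 \le CN^3p_{j,N}^2 .
$$
Since $p_{j,N}\le N\delta_{j,N}$, it follows that
$$
 \|TA\|_H+|(A,TA)_H|\le C\sum_jw_jN_j^5\,(1+\delta_{j,N_j}(A)^2),
 \qquad\sum_jw_jN_j^5\le C\beta .
$$
This bounds the exponent. By Theorem~\ref{thm:helicity} it also gives
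$|\Tr T|=|\E(A,TA)_H|\le C\beta$ and
$\|T\|_{S_2}^2=\E\|TA\|_H^2\le C\beta^2$. Finally,
$|\log\det(1+sT)|\le|\Tr T|+\|T\|_{S_2}^2$ by the bound on the spectral radius.
\end{proof}

Fix $E_0\ge1$ and put $\delta_0=c_1E_0^{-2}$, with a sufficiently small
absolute constant $c_1$. For the rest of this section $A$ is admissible and
$\delta(A)\le\delta_0$. For complex $s$ we write
$$
 \D(s)=\D_A-s\,\sigma\cdot TA .
$$
If $s$ is real, this is the Dirac operator of $A+sTA$. Suppose that $|s|\le1$,
$|z|\le E_0$ and $f=(\D(s)-z)\psi$. Then
$|\D_A\psi|\le|f|+(E_0+1)|\psi|$. Multiply (\ref{eq:defect}) by $w_j$ and sum.
By (\ref{eq:T}) and the choice of $\delta_0$ we obtain
\begin{equation}\label{eq:positive}
 \Big|\langle\psi,\sigma\cdot TA\,\psi\rangle-\int w|\psi|^2\Big|
 \le\frac12\int w\,\big(|\psi|^2+|f|^2\big).
\end{equation}

\begin{lm}[Resolvent at complex coupling]\label{lm:complex}
Let $|s|\le1$, $|z|\le E_0$, $\im s\ne0$ and $\im s\,\im z\ge0$. Then
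$\D(s)-z$ is invertible and
$$
 \|\sqrt w\,(\D(s)-z)^{-1}\sqrt w\|\le\frac3{|\im s|}.
$$
In particular $\|(1-s^2)\sqrt w\,(\D(s)-z)^{-1}\sqrt w\|\le6$ if also $|s|=1$.
\end{lm}

\begin{proof}
Let $(\D(s)-z)\psi=\sqrt w\,u$ and $y=\|\sqrt w\psi\|$. Take the inner product
with $\psi$ and consider the imaginary part. By (\ref{eq:positive}) and
$w\le1$,
$$
 y\|u\|\ge|\im s|\,\langle\psi,\sigma\cdot TA\,\psi\rangle+|\im z|\,\|\psi\|^2
 \ge\tfrac12|\im s|\,(y^2-\|u\|^2).
$$
Hence $y\le3\|u\|/|\im s|$. As $w>0$ everywhere, $\D(s)-z$ is injective. It is
Fredholm of index zero, since $\D_A$ has compact resolvent, and so it is
invertible. On the unit circle $|1-s^2|=2|\im s|$.
\end{proof}

The next lemma is the form in which we use the argument of Vafa and Witten
\cite{VW}. Its proof is in the Appendix.

\begin{lm}[Vafa--Witten bound]\label{lm:VW}
Let $A$ be any admissible potential, let $\mathcal B$ be a ball of radius
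$\ell\le L/4$, and let $E\in\R$ lie outside the spectrum of $\D_A$. Then
$\|\one_{\mathcal B}(\D_A-E)^{-1}\one_{\mathcal B}\|\ge c\ell$, with an
absolute constant $c>0$.
\end{lm}

\begin{thm}[Existence of zero modes]\label{thm:cross}
There is an absolute constant $C_2$ with the following property. If
$\delta(A)\le\delta_0$, $\kappa\ell\ge C_2$ and $L\ge4\ell$, then for every
$E\in[-E_0,E_0]$ there is an $s\in[-1,1]$ with
$\ker(\D_{A+sTA}-E)\ne\{0\}$.
\end{thm}

\begin{proof}
Suppose not. By Lemma~\ref{lm:complex}, the function
$(1-s^2)\sqrt w(\D(s)-E)^{-1}\sqrt w$ is then holomorphic near the closed unit
disc and has norm at most $6$ on the circle. The maximum principle gives
$\|\sqrt w(\D_A-E)^{-1}\sqrt w\|\le6$. But $w\ge c\kappa$ on the ball of
radius $\ell$ about $0$. By Lemma~\ref{lm:VW} the same norm is at least
$c\kappa\ell$, a contradiction if $C_2$ is large.
\end{proof}

In the other direction we have an analogue of spectral averaging for scalar
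potentials (compare \cite{CHK}).

\begin{prop}[Spectral averaging]\label{prop:average}
If $\delta(A)\le\delta_0$, then for every interval $I\subset[-E_0,E_0]$ of
positive length
$$
 \int_{-1/2}^{1/2}\sqrt w\,\one_I(\D_{A+sTA})\sqrt w\,ds\le8\pi|I| .
$$
\end{prop}

\begin{proof}
We may take $I=[E-\eta,E+\eta]$. Let $z=E+i\eta$. The function
$(1-s^2)\sqrt w(\D(s)-z)^{-1}\sqrt w$ is holomorphic near the closed upper
half disc. Moving the contour to the semicircle shows that its integral over
$[-1,1]$ has norm at most $6\pi$. Now take imaginary parts. For real $s$ we
have $\im(\D(s)-z)^{-1}\ge|I|^{-1}\one_I(\D(s))$, and $1-s^2\ge3/4$ for
$|s|\le1/2$.
\end{proof}

\section{The density of states on $\T_L$ and $\R^3$}\label{sec:main}

\subsection{The density of states and the condensate}

\begin{thm}[Density of states]\label{thm:main}
For every $E_0\ge1$ there are constants $0<c\le C<\infty$ and $L_0$ such that
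$$
 c\,|I|\le\nu_L(I)\le C\,|I|
$$
for all intervals $I\subset[-E_0,E_0]$ and all $L_0\le L\le\infty$. In
particular $d\nu=\rho(\lambda)\,d\lambda$, where $\rho$ and $1/\rho$ are
locally essentially bounded on $\R$.
\end{thm}

The Maxwell field of charge $e$ on $\R^3$ is $e^2A(e^2x)$. Its Dirac operator
is unitarily equivalent to $e^2\D_A$, so its density of states is
$\rho_e(\lambda)=e^4\rho(\lambda/e^2)$. This gives (\ref{eq:intro}).

To define the condensate, take two fermions $\psi_1,\psi_2$ with Euclidean
propagators $(i\D_A+m)^{-1}$ and $(i\D_A-m)^{-1}$. For $m=0$ the action has a
$U(2)$ flavor symmetry, which the mass reduces to $U(1)\times U(1)$. The order
parameter $\frac12\langle\bar\psi_1\psi_1-\bar\psi_2\psi_2\rangle$ is, up to
sign, the expected trace per unit volume of $m(\D_A^2+m^2)^{-1}$. As for free
fermions, a divergent multiple of $m$ has to be subtracted. We set
$$
 \Sigma_e(m)=\int\Big(\frac m{\lambda^2+m^2}-\frac m{\lambda^2+e^4}\Big)
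 \rho_e(\lambda)\,d\lambda ,
$$
which converges by (\ref{eq:tempered}). Another choice of the subtraction
scale changes this by $O(m)$. The symmetry is spontaneously broken if
$\Sigma_e(m)$ stays away from zero as $m\downarrow0$. Note that the cutoff and
the volume have been sent to infinity first.

\begin{thm}[Symmetry breaking in quenched QED$_3$]\label{thm:condensate}
There are absolute constants $0<c\le C<\infty$ such that for every $e>0$
$$
 c\,e^4\le\liminf_{m\downarrow0}\Sigma_e(m)
 \le\limsup_{m\downarrow0}\Sigma_e(m)\le C\,e^4 .
$$
\end{thm}

\begin{proof}
By scaling we may take $e=1$. By (\ref{eq:tempered}), the region $|\lambda|>1$
contributes $O(m)$, and so does the subtracted term on $[-1,1]$. To the
remaining term apply Theorem~\ref{thm:main} and
$\int_{-1}^1m(\lambda^2+m^2)^{-1}d\lambda\to\pi$.
\end{proof}

\begin{remark}[The Pauli operator]
The integrated density of states of $\D_A^2$ at an energy $E\le e^4$ lies
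between $c\,e^4\sqrt E$ and $C\,e^4\sqrt E$. Without a field it is
$E^{3/2}/3\pi^2$. Thus the thermal field, which has mean zero, gives the Pauli
operator as many low energy states as the lowest Landau band of a constant
field of strength of order $e^4$.
\end{remark}

\begin{remark}
We do not prove that $\rho$ is continuous, and so we do not prove that the
upper and lower limits in Theorem~\ref{thm:condensate} agree. We make no claim
about the theory with dynamical fermions, where the determinant suppresses
fields near a zero mode; see \cite{KN0} for simulations.
\end{remark}

By Prop.~\ref{prop:thermo} it suffices to prove Theorem~\ref{thm:main} for
$L<\infty$, and we may assume $|I|>0$. Constants may now depend on $E_0$.

\subsection{Proof of the lower bound}

Take $\ell=n^2$ and $\kappa=C_2/\ell$. Fix $n$ so large that $\kappa n\le c_0$
and $\Pb(\delta(A)\le\delta_0)\ge1/2$. This is possible by (\ref{eq:tail})
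with $\gamma q=7$. Let $L\ge4\ell$.

Suppose that $\delta(A)\le\delta_0$. For real $s$ the eigenvalues
$\lambda_k(s)$ and normalized eigenspinors $\psi_k(s)$ of $\D(s)$ can be
chosen analytic \cite[Theorem VII.3.9]{Ka}. If $|s|\le1$ and
$\lambda_k(s)\in I$, then (\ref{eq:positive}) gives
$$
 |\lambda_k'(s)|=|\langle\psi_k,\sigma\cdot TA\,\psi_k\rangle|
 \le\frac32\int w|\psi_k|^2 .
$$
By Theorem~\ref{thm:cross} the sets $\lambda_k([-1,1])$ cover $I$. With
$F(A)=\Tr[w\one_I(\D_A)]$ we therefore have
$$
 |I|\le\sum_k\int_{-1}^1\one_I(\lambda_k(s))\,|\lambda_k'(s)|\,ds
 \le\frac32\int_{-1}^1F(A+sTA)\,ds .
$$
Take the expectation over the event $\delta(A)\le\delta_0$. On this event
$J_s\ge c$ by Lemma~\ref{lm:measure}, since $\beta$ is now a fixed number.
Hence
$$
 \frac{|I|}2\le C\,\E\,F(A)=C\,\nu_L(I)\int w\le C\kappa\ell^3\,\nu_L(I).
$$
Neither $\kappa$ nor $\ell$ depends on $L$ or $I$. \qed

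\subsection{Proof of the upper bound}

Here we cannot discard the fields with a large defect. We treat them by
passing to higher frequencies. Take $\ell=1$ and $\kappa=n^{-5}$, so that
$\beta=1$. Write $T_n,\delta_n$ for $T,\delta$. Let $n$ run through the powers
of two with $n\ge n_0$, where $n_0$ is large, and put
$$
 \Omega_{n_0}=\{\delta_{n_0}\le\delta_0/4\},\qquad
 \Omega_n=\{\delta_n\le\delta_0/4<\delta_{n/2}\}\quad(n>n_0).
$$
By (\ref{eq:tail}) these events cover almost all fields. Let
$$
 F_n(A)=\Tr\big[P_n\chi_0\one_I(\D_A)\chi_0P_n\big].
$$
On $\Omega_n$ apply (\ref{eq:defect}), with $j=0$ and $N=N_0=n$, to the
eigenspinors with eigenvalue in $I$. We get
$$
 \Tr[\chi_0^2\one_I(\D_A)]\le F_n(A)
 +\delta_0(1+E_0^2)\Tr[\one_{Q_0}\one_I(\D_A)].
$$
The expectations of the two traces are $\nu_L(I)\int\chi_0^2$ and
$\nu_L(I)|Q_0|$, and they are finite by (\ref{eq:tempered}). Since $c_1$ is
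small, the last term can be absorbed. Thus
\begin{equation}\label{eq:levels}
 \nu_L(I)\le C\sum_{n\ge n_0}\E[\one_{\Omega_n}F_n].
\end{equation}
By Lemma~\ref{lm:measure},
\begin{equation}\label{eq:avg}
 \E[\one_{\Omega_n}F_n]=\E\int_{-1/2}^{1/2}
 (\one_{\Omega_n}F_n)(A+sT_nA)\,J_s(A)\,ds .
\end{equation}

Suppose that $A'=A+sT_nA\in\Omega_n$ for some $|s|\le1/2$, and let $h=A'-A$.
Then $h=sT_nA'-sT_nh$. By (\ref{eq:T}),
$\|h\|_{L^\infty}\le2\|T_nA'\|_{L^\infty}\le Cn^{-4}$. Choose $n_0$ so that the
last term in Lemma~\ref{lm:stable} is at most $\delta_0/8$. That lemma, used
in both directions, gives
$$
 \delta_n(A)\le\delta_0,\qquad\mbox{and}\qquad
 \delta_{n/2}(A)>\delta_0/24\quad\mbox{if }n>n_0 .
$$
Only fields $A$ with these properties contribute to (\ref{eq:avg}). For them
$J_s\le C$ and Prop.~\ref{prop:average} applies. The rank of $P_n$ is at most
$Cn$, and $w\ge cn^{-5}$ on the support of $\chi_0$. Hence
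$$
 \int_{-1/2}^{1/2}F_n(A+sT_nA)\,ds\le Cn^6|I| .
$$
For $n>n_0$ we conclude from (\ref{eq:tail}), with $\gamma q=7$, that
$$
 \E[\one_{\Omega_n}F_n]\le Cn^6|I|\;\Pb(\delta_{n/2}>\delta_0/24)
 \le Cn^{-1}|I| .
$$
The term $n=n_0$ is at most $Cn_0^6|I|$. Summing over the powers of two in
(\ref{eq:levels}) completes the proof of Theorem~\ref{thm:main}. \qed

\section{Lower bound on the correlation length}\label{sec:goldstone}

Let $L=\infty$, $e=1$ and $G=(\D_A+im)^{-1}$. We shall see that $G$ has a
locally square integrable kernel off the diagonal. Put
$$
 \Pi_m(x)=\int_\square\E\,\mbox{tr}\big[G(x+y,y)^*G(x+y,y)\big]\,dy .
$$
Up to sign this is the two point function of $\bar\psi_1\psi_2$, the field
which should create the Goldstone boson.

\begin{thm}[Divergence of the correlation length]\label{thm:goldstone}
For $0<m\le1$,
$$
 \int\min(|x|^2,1)\,\Pi_m(x)\,dx\le\frac Cm,\qquad
 \int|x|^4\,\Pi_m(x)\,dx\ge c\,m^{-7/3}.
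$$
\end{thm}

The fourth root of the ratio of the second integral to the first is a
correlation length, and it is at least $c\,m^{-1/3}$. In particular there is
no bound $\Pi_m(x)\le Cm^{-1}\exp(-c|x|)$ for $|x|\ge1$ uniformly in $m$, as
there would be in a localized phase. The proof uses a winding number, in the
manner of the delocalization arguments for topological insulators \cite{PS}.

\begin{proof}
On bounded, translation covariant random operators,
$\tau(B)=\E\Tr[\one_\square B\one_\square]$ is a semifinite trace. In this
proof $\|B\|_p=\tau(|B|^p)^{1/p}$. We use cyclicity and H\"older's inequality
for these norms; see \cite{DL}. The automorphisms
$B\mapsto e^{ik\cdot x}Be^{-ik\cdot x}$ preserve $\tau$. Let
$\partial_j=i[x_j,\cdot]$ be their generators. Then $\tau(\partial_jB)=0$
whenever the derivative exists in the norm $\|\cdot\|_1$.

By (\ref{eq:tempered}), $\|G\|_p<\infty$ for $p\ge4$. The automorphisms send
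$\D_A$ to $\D_A-\sigma\cdot k$. Hence $\partial_jG=G\sigma_jG$, all
derivatives of $G$ have finite $2$-norm, and the differentiations below are
justified by the resolvent identity. In particular $[x_j,G]$ has a locally
square integrable kernel, and
$$
 \|\partial_j^rG\|_2^2=\int x_j^{2r}\,\Pi_m\le
 \mathcal M_{2r}:=\int|x|^{2r}\,\Pi_m\qquad(r=1,2).
$$

Let $G_1=(\D_A+i)^{-1}$. Then $\|\partial_jG_1\|_2\le\|G_1\|_4^2\le C$. By
Theorem~\ref{thm:main} and (\ref{eq:tempered}),
$$
 \|G-G_1\|_2^2\le\int\frac{d\nu(\lambda)}{(\lambda^2+m^2)(\lambda^2+1)}
 \le\frac Cm .
$$
These two bounds give the first inequality of the theorem.

For the second, put $R=G^*G$ and sum over repeated indices. We claim that
\begin{equation}\label{eq:winding}
 \mathcal W:=\epsilon_{ijk}\,\tau(R\sigma_iR\sigma_jR\sigma_k)
 =\frac{3i}{8\pi m^3}.
\end{equation}
For $A=0$ this follows from
$\epsilon_{ijk}\mbox{tr}(\sigma_i\sigma_j\sigma_k)=12i$ and
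$(2\pi)^{-3}\int(p^2+m^2)^{-3}dp=(32\pi m^3)^{-1}$.

Next let $A$ be bounded and covariant, and consider the path $tA$. Let
$\mathcal U=1-2imG$, which is unitary, and let $\omega$ be the one-form with
components
$$
 \omega_j=\mathcal U^{-1}\partial_j\mathcal U=-2im\,G^*\sigma_jG .
$$
Then $\mathcal W$ is a constant multiple of
$\tau(\omega\wedge\omega\wedge\omega)$. With
$u=\mathcal U^{-1}\partial_t\mathcal U$ we have
$\partial_t\omega=du+[\omega,u]$ and $d\omega=-\omega\wedge\omega$. Therefore
$$
 \partial_t\,\tau(\omega\wedge\omega\wedge\omega)
 =3\tau(du\wedge\omega\wedge\omega)
 =3\tau\big(d(u\,\omega\wedge\omega)\big)=0 .
$$
So (\ref{eq:winding}) holds for bounded potentials.

Apply this to $A_{\le\Lambda}\one_{\{|A_{\le\Lambda}|\le a\}}$. Let first
$a\to\infty$ and then $\Lambda\to\infty$. For a real $\theta\in C_c^\infty$
with $\int\theta^2=1$ we have
$\mathcal W=\epsilon_{ijk}\E\Tr[(\theta R)\sigma_iR\sigma_j(R\theta)\sigma_k]$.
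In both limits $R$ converges strongly, and $\theta R$ converges in $S_2$ with
a square integrable bound. For $\Lambda\to\infty$ this is (\ref{eq:HS}). For
$a\to\infty$ it follows from (\ref{eq:local}) in the same way: the potential
in the window is eventually independent of $a$, and it is bounded by
$\|\zeta A_{\le\Lambda}\|_{L^\infty}$. This proves (\ref{eq:winding}).

Since $G^*\sigma_jG=\mathcal U^{-1}\partial_jG$, H\"older's inequality gives
$|\mathcal W|\le6\max_j\|\partial_jG\|_3^3$. Write $\partial=\partial_j$. An
integration by parts shows that
$$
 \|\partial G\|_4^4
 =-\tau\big(G^*\,\partial(\partial G\,\partial G^*\,\partial G)\big)
 \le\frac3m\,\|\partial^2G\|_2\,\|\partial G\|_4^2 .
$$
Hence $\|\partial G\|_3^3\le\|\partial G\|_2\|\partial G\|_4^2
\le3m^{-1}(\mathcal M_2\mathcal M_4)^{1/2}$. By (\ref{eq:winding}),
$$
 \mathcal M_2\,\mathcal M_4\ge(48\pi m^2)^{-2}.
$$
The first inequality of the theorem and the Cauchy--Schwarz inequality give
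$\mathcal M_2\le Cm^{-1}+(Cm^{-1}\mathcal M_4)^{1/2}$. Therefore
$\mathcal M_4\ge c\min(m^{-3},m^{-7/3})=c\,m^{-7/3}$.
\end{proof}

\appendix
\section{Appendix: Gaussian estimates and the Vafa--Witten bound}

\subsection{Proof of Lemma \ref{lm:gauss}}

From the covariance, $\E|\nabla^rA_N(x)|^2\le C_rN^{2r+1}$ and
$\E|\nabla^ra_N(x)|^2\le C_rN^{2r-1}$, uniformly in $L$. Cover the window by
$CN^3$ cubes of side $1/N$ and use the embedding of $W^{1,q}$ in $L^\infty$,
$q>3$, on each. This gives
$$
 \big(\E\sup|\nabla^rA_N|^q\big)^{1/q}\le C_qN^{r+1/2+3/q},
$$
and the same for $Na_N$. Divide by $N^{r+0.51}$ and sum over $N$ and $r\le4$.
For $q>300$ the sum converges in $L^q(\Pb)$. This proves (\ref{eq:sup}).

For (\ref{eq:quad}), note that the spectral density of $u$ is at most
$CN^{-4}$ and is supported in $|k|\le2N$. That of $A_{N'}$ is at most
$C{N'}^{-2}$ and is supported in $|k'|\le2N'$. By Wick's formula and the
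Cauchy--Schwarz inequality, the variance of a component of
$\int f\,u\otimes A_{N'}$ is at most
$$
 \frac{C}{N^4{N'}^2L^6}\sum_{|k|\le2N,\ |k'|\le2N'}|\hat f(k+k')|^2
 \le\frac{C\min(N,N')^3}{N^4{N'}^2}\|f\|^2
 \le\frac{C\|f\|^2}{\max(N,N')^2}.
$$
Here $\hat f(k)=\int fe^{-ik\cdot x}$, and for $L=\infty$ the sums are
integrals. The $L^q(\Pb)$ norm of a quadratic polynomial in Gaussian variables
is at most $C_q$ times its $L^2(\Pb)$ norm \cite[Theorem 5.10]{Ja}. Take
$f=\eta e^{ip\cdot x}$ with $p\in(2\pi/b)\Z^3$, and use Minkowski's inequality
and $\sum_p(1+p^2)^{-2}<\infty$. The left side of (\ref{eq:quad}) then has
$L^q(\Pb)$ norm at most $C_q\max(N,N')^{-1}$. Multiply by $\max(N,N')^{1/2}$
and sum over $N,N'$. We let $K$ be $1$ plus all the sums obtained. \qed

\subsection{Proof of Lemma \ref{lm:VW}}

By norm resolvent convergence we may assume that $A$ is smooth. Choose a
smooth map $g:\T_L\to SU(2)$ of degree one, equal to $1$ outside $\mathcal B$,
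with $|\nabla g|\le C/\ell$. On spinors with values in $\C^2\otimes\C^2$ let
$\D=\D_A\otimes1$, and let $g$ act on the second factor. Then
$$
 g^{-1}\D g=\D+Z,\qquad Z=-i\sum_j\sigma_j\otimes g^{-1}\partial_jg .
$$
The matrix $Z$ is Hermitian, is supported in $\mathcal B$, and satisfies
$\|Z\|\le C/\ell$.

The endpoints of the path $\D+tZ$, $0\le t\le1$, are conjugate by $g$. Its
spectral flow through $E$ is therefore, up to sign, the index of the Dirac
operator on $S^1\times\T_L$ twisted by the bundle with clutching function $g$
\cite[Sect.~7]{APS}. By the index theorem this is $\pm\deg g\ne0$; see
\cite{VW}. Hence there are $t\in(0,1)$ and $\psi\ne0$ with
$\psi=-t(\D-E)^{-1}Z\psi$. In particular $\one_{\mathcal B}\psi\ne0$, and
$$
 \|\one_{\mathcal B}\psi\|\le\frac C\ell\,
 \|\one_{\mathcal B}(\D_A-E)^{-1}\one_{\mathcal B}\|\,
 \|\one_{\mathcal B}\psi\| .
$$
Dividing by $\|\one_{\mathcal B}\psi\|$ proves the lemma. \qed

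\begin{thebibliography}{99}
\bibitem{AMN} C. Adam, B. Muratori, C. Nash, {\it Zero modes of the Dirac
operator in three dimensions}, Phys. Rev. D {\bf 60} (1999), 125001.
\bibitem{ABKW} T. Appelquist, M. Bowick, D. Karabali, L. C. R. Wijewardhana,
{\it Spontaneous chiral-symmetry breaking in three-dimensional QED},
Phys. Rev. D {\bf 33} (1986), 3704.
\bibitem{APS} M. F. Atiyah, V. K. Patodi, I. M. Singer, {\it Spectral
asymmetry and Riemannian geometry III}, Math. Proc. Cambridge Philos. Soc.
{\bf 79} (1976), 71--99.
\bibitem{BE} A. A. Balinsky, W. D. Evans, {\it On the zero modes of Pauli
operators}, J. Funct. Anal. {\bf 179} (2001), 120--135.
\bibitem{BC} T. Banks, A. Casher, {\it Chiral symmetry breaking in confining
theories}, Nucl. Phys. B {\bf 169} (1980), 103--125.
\bibitem{BDA} M. Buchhold, S. Diehl, A. Altland, {\it Vanishing density of
states in weakly disordered Weyl semimetals}, arXiv:1805.00018.
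\bibitem{Ch} P. R. Chernoff, {\it Essential self-adjointness of powers of
generators of hyperbolic equations}, J. Funct. Anal. {\bf 12} (1973), 401--414.
\bibitem{CHK} J.-M. Combes, P. D. Hislop, F. Klopp, {\it An optimal Wegner
estimate and its application to the global continuity of the integrated
density of states for random Schr\"odinger operators}, Duke Math. J.
{\bf 140} (2007), 469--498.
\bibitem{DL} G. De Nittis, M. Lein, {\it Linear Response Theory: An
Analytic-Algebraic Approach}, Springer, 2017.
\bibitem{El} D. M. Elton, {\it The local structure of zero mode producing
magnetic potentials}, Commun. Math. Phys. {\bf 229} (2002), 121--139.
\bibitem{EH} L. Erd\H os, D. Hasler, {\it Wegner estimate and Anderson
localization for random magnetic fields}, arXiv:1012.5185.
\bibitem{ES} L. Erd\H os, J. P. Solovej, {\it The kernel of Dirac operators on
$\mathbb S^3$ and $\R^3$}, Rev. Math. Phys. {\bf 13} (2001), 1247--1280.
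\bibitem{FL} R. L. Frank, M. Loss, {\it Which magnetic fields support a zero
mode?}, J. Reine Angew. Math. {\bf 788} (2022), 1--36.
\bibitem{FLL} J. Fr\"ohlich, E. H. Lieb, M. Loss, {\it Stability of Coulomb
systems with magnetic fields I}, Commun. Math. Phys. {\bf 104} (1986),
251--270.
\bibitem{Fry} M. P. Fry, {\it QED in inhomogeneous magnetic fields},
Phys. Rev. D {\bf 54} (1996), 6444.
\bibitem{GS} M. Golterman, Y. Shamir, {\it Localization in lattice QCD},
Phys. Rev. D {\bf 68} (2003), 074501.
\bibitem{GIP} M. Gubinelli, P. Imkeller, N. Perkowski, {\it Paracontrolled
distributions and singular PDEs}, Forum Math. Pi {\bf 3} (2015), e6.
\bibitem{HK} S. Hands, J. B. Kogut, Nucl. Phys. B {\bf 335} (1990), 455.
\bibitem{HM} P. D. Hislop, P. M\"uller, {\it A lower bound for the density of
states of the lattice Anderson model}, Proc. Amer. Math. Soc. {\bf 136}
(2008), 2887--2893.
\bibitem{Ja} S. Janson, {\it Gaussian Hilbert Spaces}, Cambridge University
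Press, 1997.
\bibitem{KN0} N. Karthik, R. Narayanan, {\it No evidence for bilinear
condensate in parity-invariant three-dimensional QED with massless fermions},
Phys. Rev. D {\bf 93} (2016), 045020.
\bibitem{KN} N. Karthik, R. Narayanan, {\it Flavor and topological current
correlators in parity-invariant three-dimensional QED}, arXiv:1705.11143.
\bibitem{Ka} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed.,
Springer, 1976.
\bibitem{LS} J. Lampart, J. Schmidt, {\it On Nelson-type Hamiltonians and
abstract boundary conditions}, Commun. Math. Phys. {\bf 367} (2019), 629--663.
\bibitem{LY} M. Loss, H.-T. Yau, {\it Stability of Coulomb systems with
magnetic fields III}, Commun. Math. Phys. {\bf 104} (1986), 283--290.
\bibitem{MM} L. Morin, A. Mouzard, {\it 2D random magnetic Laplacian with
white noise magnetic field}, arXiv:2101.05020.
\bibitem{NHS} R. Nandkishore, D. A. Huse, S. L. Sondhi, {\it Dirty Weyl
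fermions: rare region effects near 3D Dirac points}, arXiv:1307.3252.
\bibitem{Pi} R. D. Pisarski, {\it Chiral-symmetry breaking in
three-dimensional electrodynamics}, Phys. Rev. D {\bf 29} (1984), 2423.
\bibitem{PS} E. Prodan, H. Schulz-Baldes, {\it Bulk and Boundary Invariants
for Complex Topological Insulators}, Springer, 2016.
\bibitem{RS} M. Reed, B. Simon, {\it Methods of Modern Mathematical Physics I},
Academic Press, 1980.
\bibitem{SDB} B. Sbierski, K. S. C. Decker, P. W. Brouwer, {\it Weyl node with
random vector potential}, arXiv:1606.09209.
\bibitem{VW} C. Vafa, E. Witten, {\it Eigenvalue inequalities for fermions in
gauge theories}, Commun. Math. Phys. {\bf 95} (1984), 257--276.
\bibitem{WZ} G. Wang, M. Zhang, {\it The sharp curl-Sobolev inequality},
arXiv:2607.23827.
\bibitem{We} F. Wegner, {\it Bounds on the density of states in disordered
systems}, Z. Phys. B {\bf 44} (1981), 9--15.
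\bibitem{Wi} J. H. Wilson, {\it Non-vanishing density of states in disordered
Weyl semimetals}, arXiv:2609.30372.
\end{thebibliography}

\end{document}
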